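\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{fact}{Fact}
\newtheorem*{theoremA}{Theorem~A}
\newtheorem*{corollaryB}{Corollary~B}
\newtheorem*{theoremC}{Theorem~C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\red}{\mathrm{red}}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Hz}{H^0}
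\DeclareMathOperator{\Spec}{Spec}

\title{Bertini-type regularity theorems for strictly small sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show, unconditionally, that an ample Hermitian line bundle on a normal projective arithmetic surface has a power with a strictly small section whose divisor is regular and irreducible. On a regular projective arithmetic variety of any dimension, strictly small sections cut out the spectrum of a ring of integers and, after a finite extension of the base, a complete flag of regular subschemes.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

In Arakelov geometry the role of a hyperplane is played by a \emph{strictly small} section of a Hermitian line bundle, that is, an integral section of supremum norm less than $1$.
The available Bertini theorem for such sections gives smoothness on the generic fiber.

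\begin{fact}[{\cite[Theorems~4.2 and 5.3]{Moriwaki}, \cite[Corollary~B]{Ikoma}}]
Let $\overline{A}$ be a continuous Hermitian line bundle on a generically smooth projective arithmetic variety $X$ such that
\begin{itemize}
\item[$(*)$] $A$ is ample, and $\Hz(X,mA)$ is generated by strictly small sections for every $m\gg1$.
\end{itemize}
Then some $m\overline{A}$ has a strictly small section $s$ with $\div(s)_{\QQ}$ smooth, and $s$ can be chosen not to vanish at finitely many given points.
\end{fact}

When $X$ is regular, one would like $\div(s)$ itself to be regular.
This imposes a condition at every prime, of the same nature as asking that a discriminant be squarefree.
Poonen \cite[Theorem~5.1]{Poonen} derived the existence of regular hypersurface sections from the $abc$ conjecture, with no control of the norm.
Bhargava, Shankar, and Wang \cite{BSW} removed the $abc$ conjecture for $X=\PP^1_{\ZZ}$, working in a fixed degree and letting the norm tend to infinity.
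For strictly small sections of ample Hermitian line bundles, Charles \cite{Charles} proved that $\div(s)$ is irreducible with probability tending to $1$.
Xiaozong Wang \cite{Wang} proved that, for a small $\eps>0$, it is regular over all primes $p\leq e^{\eps m}$ with probability tending to $\zeta_X(\dim X+1)^{-1}$.
These results leave open whether a given arithmetic surface carries even one strictly small section with regular divisor, and Poonen's argument does not supply one under the $abc$ conjecture.
The case $n=1$ of our main theorem answers this question.

\begin{theoremA}
Let $X$ be a projective arithmetic variety with $n:=\dim X_{\QQ}\geq1$.
Suppose that $X$ is regular, or that $n=1$ and $X$ is normal.
Let $\overline{A}$ be a continuous Hermitian line bundle satisfying $(*)$, and let $x_1,\dots,x_q$ be points of $X$.
Then there exist integers $m_i\geq1$ and sections $s_i\in\Hz(X,m_iA)$, $i=1,\dots,n$, such that
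\begin{enumerate}
\item[\textup{(1)}] the scheme $\div(s_1)\cap\dots\cap\div(s_n)$ is isomorphic to the spectrum of the ring of integers of a number field,
\item[\textup{(2)}] this scheme contains none of $x_1,\dots,x_q$, and
\item[\textup{(3)}] $\|s_i\|_{\sup}<1$ for every $i$.
\end{enumerate}
\end{theoremA}

There is no hypothesis on the closed fibers of $X$ or on the curvature of $\overline{A}$.
Smallness bounds the height of the resulting curve.

\begin{corollaryB}
In the situation of Theorem~A, suppose that the metric is $C^\infty$ and semipositive.
Then there are infinitely many closed points $x\in X_{\QQ}$ such that $\Spec(O_{k(x)})\to X$ is a closed immersion and
\[
 h_{\overline{A}}(x)\leq\frac{\widehat{\deg}\bigl(\widehat{c}_1(\overline{A})^{n+1}\bigr)}{\deg\bigl(c_1(A_{\QQ})^n\bigr)}.
\]
\end{corollaryB}

For many purposes in Arakelov geometry a finite extension of the base is harmless.
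Autissier \cite{Autissier} used one to find hyperplane sections of bounded height that meet the smooth fibers transversally.
We obtain sections that are moreover strictly small and whose zero schemes are regular along the bad fibers as well.

\begin{theoremC}
Let $X$ be a regular projective arithmetic variety with $n:=\dim X_{\QQ}\geq1$, let $\overline{A}$ satisfy $(*)$, and let $x_1,\dots,x_q$ be points of $X$.
Then there exist a number field $K$, unramified at any prescribed finite set of primes, and strictly small sections $s_i\in\Hz(X_{O_K},m_iA)$, $i=1,\dots,n$, such that the schemes $Y_0:=X_{O_K}$ and $Y_i:=Y_{i-1}\cap\div(s_i)$ have the following properties.
\begin{enumerate}
\item[\textup{(1)}] Each $Y_i$ is regular, and flat of relative dimension $n-i$ over $O_K$.
\item[\textup{(2)}] Each $Y_i$ is smooth over $O_K$ at every point lying over the smooth locus of $X\to\Spec(\ZZ)$.
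\item[\textup{(3)}] No point of $Y_1$ lies over any of $x_1,\dots,x_q$.
\end{enumerate}
\end{theoremC}

These theorems fall short of the full conjectural picture in two respects.
We do not prove that the strictly small sections with regular divisor have positive density.
For $n\geq2$, we do not obtain a regular divisor without extending the base.

The difficulty in Theorem~A is that a squarefree sieve needs coefficients that are very large compared with the degree, whereas smallness allows only coefficients of size $e^{\eps m}$ in degree $m$.
On a surface we reconcile the two by using sections
\[
 s=G(t_0^M,t_1^M).
\]
Here $(t_0:t_1)$ is a finite morphism to $\PP^1_{\ZZ}$ given by small sections, $G$ is a binary form of \emph{fixed} degree $d$, and $M\to\infty$.
The coefficients of $G$ may then be as large as $e^{\eps dM}$, so the tail estimate of \cite{BSW} applies.
The price is that the branch points move with $M$, and $G$ must take squarefree values at them.
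Their heights are $e^{O(M)}$ with a constant independent of $d$, and this makes a second sieve possible once $d$ is large.

Several of the tools are borrowed.
Finite morphisms to $\PP^n_{\ZZ}$, without bounds on the coefficients, are constructed in \cite{CMPT,GLL}.
Perturbation by $p$-th powers comes from \cite{Poonen}.
The use of a polynomial degree bound to preserve smallness comes from \cite{Moriwaki,Ikoma}.
Irreducibility is forced by congruences as in \cite{Ekedahl}, and Lemma~\ref{lem:skolem} is a Skolem problem of the kind studied in \cite{MB,Autissier}.

\subsection*{Notation and conventions}

A \emph{projective arithmetic variety} is an integral scheme that is projective and flat over $\ZZ$.
It is a \emph{surface} if it has dimension $2$.
We write $X_p$ for the fiber over a prime $p$, and $h$ for the absolute logarithmic Weil height.

Unless otherwise stated, a \emph{form} is a homogeneous element of $\ZZ[X_0,\dots,X_N]$.
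We denote by $|P|$ the sum of the absolute values of the coefficients of $P$, so that $|PQ|\leq|P||Q|$.
A form of degree $r\geq1$ is \emph{$\eps$-small} if $|P|\leq e^{\eps r}$.
Binary forms are written in $T_0,T_1$, and $T:=T_1/T_0$.

We use the following criterion without further mention.
Let $X$ be regular at a closed point $x$.
Functions that vanish at $x$ and are linearly independent in $\mm_x/\mm_x^2$ define a subscheme that is regular at $x$.
It suffices to check the independence after restricting to some subscheme through $x$.

\section{Forms with subexponential coefficients}

This section contains the constructions that need no sieve.
All of them rest on the first lemma.

\begin{lemma}\label{lem:unit}
Let $Z\subseteq\PP^N_{\ZZ}$ be a closed subscheme that is finite over $\ZZ$.
For every $\eps>0$ there is an $\eps$-small form with no zero on $Z$.
\end{lemma}

\begin{proof}
Every closed point of $\PP^N_{\ZZ}$ lies on a horizontal curve.
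We may therefore assume that $Z=\Spec(O)$, where $O$ is an order in a product of number fields $K_j$.
The Picard group of $O$ is finite, so some $\OO_Z(r_0)$ with $r_0\geq1$ has a generator $u$.

Represent each $z\in Z(\CC)$ by a vector with $\max_i|z_i|=z_{i(z)}=1$.
By the product formula, the sum of $\log|u(z)|$ over the complex points of the $j$-th component $Z_j$ is $-r_0[K_j:\QQ]\,h(Z_{j,\QQ})\leq0$.
The group $O^\times$ has finite index in $\prod_jO_{K_j}^\times$.
Hence Dirichlet's unit theorem gives a constant $C$ and units $\eta_k\in O^\times$ such that $|(\eta_ku^k)(z)|\leq C$ for all $z$ and all $k\geq1$.

For $k\gg1$, lift $\eta_ku^k$ to a form $P'$ of degree $r:=kr_0$.
Fix complex forms $L_z$ of a common degree $a$ such that $L_z(z)=1$ and $L_z(z')=0$ for $z'\neq z$.
Then
\[
 P'':=\sum_{z\in Z(\CC)}P'(z)L_zX_{i(z)}^{r-a}
\]
agrees with $P'$ on $Z(\CC)$, and $|P''|=O(1)$.
Since $Z$ is reduced and flat, $P'-\mathrm{Re}\,P''$ lies in $I_r\otimes\RR$, where $I$ is the homogeneous ideal of $Z$.
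The group $I_r$ is generated by $O(r^N)$ monomial multiples of a fixed finite set of forms.
Rounding the coefficients with respect to these generators, we find $Q\in I_r$ with $|P'-Q|=O(r^N)$.
The form $P'-Q$ generates $\OO_Z(r)$ and is $\eps$-small for $k\gg1$.
\end{proof}

\begin{lemma}\label{lem:noether}
Let $X\subseteq\PP^N_{\ZZ}$ be a closed subscheme whose fibers have dimension at most $n$.
For every $\eps>0$ there are $\eps$-small forms $t_0,\dots,t_n$ of the same degree with no common zero on $X$.
\end{lemma}

\begin{proof}
The case $n=0$ is Lemma~\ref{lem:unit}.
Let $n\geq1$, and cut $X$ by $n$ linear forms having finitely many common zeros on $X_{\QQ}$.
For all but finitely many $p$, the horizontal part of this intersection meets every $n$-dimensional component of $X_p$.
Adding finitely many closed points, we get a scheme $Z\subseteq X$, finite over $\ZZ$, that has this property for all $p$.
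Let $t_n$ be given by Lemma~\ref{lem:unit} for $Z$.
The fibers of $X\cap\div(t_n)$ have dimension at most $n-1$, so induction applies.
Passing to powers makes the degrees equal.
\end{proof}

\begin{lemma}\label{lem:separable}
Let $X\subseteq\PP^N_{\ZZ}$ be a projective arithmetic surface.
For every $\eps>0$ there are $\eps$-small forms $t_0,t_1$ of the same degree, with no common zero on $X$, such that $(t_0:t_1)\colon(X_p)_{\red}\to\PP^1_{\FF_p}$ is \'etale outside a finite set for every prime $p$.
\end{lemma}

\begin{proof}
Take $(\eps/2)$-small forms $t_0,t_1$ from Lemma~\ref{lem:noether}.
Let $\delta$ be the degree of the finite morphism they define, and put $z:=t_1/t_0$.
If $p>\delta$, then $z$ has degree less than $p$ on each reduced irreducible component $\Gamma$ of $X_p$, and so $dz\neq0$ on $\Gamma$.

Let $\mathcal{G}$ be the finite set of components of the fibers $X_p$ with $p\leq\max(2,\delta)$.
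For $\Gamma\in\mathcal{G}$ over $p$, choose regular functions $f,y$ on the affine scheme $X\setminus\div(t_0)$ such that $f$ vanishes identically on all members of $\mathcal{G}$ except $\Gamma$, and $dy\neq0$ on $\Gamma$.
Then $g_\Gamma:=f^py$ has nonzero differential on $\Gamma$ and vanishes on the other members.
Write $Q/t_0^c$ for the sum of the $g_\Gamma$ over those $\Gamma\in\mathcal{G}$ on which $d(z^2)=0$.
If $j\geq2$ is a power of $2$, then $z^j+Q/t_0^c$ has nonzero differential on every component of every closed fiber.
For large such $j$, the forms $t_0^j$ and $t_1^j+Qt_0^{j-c}$ have all the required properties.
\end{proof}

We next reduce the dimension.
On the generic fiber we need only a crude degree estimate.

\begin{lemma}\label{lem:sard}
Let $X\subseteq\PP^N_{\CC}$ be smooth of pure dimension $n$.
There is an integer $C$ with the following property.
If $P_0,\dots,P_a$ are complex forms of degree $m\geq2$, where $1\leq a\leq n$, and if $F\geq1$ is an integer, then the map $(P_i/P_0)_i\colon X\setminus\{P_0=0\}\to\CC^a$ has a regular value in $\{0,F,2F,\dots,m^CF\}^a$.
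\end{lemma}

\begin{proof}
The critical locus is defined by equations of degree $O(m)$.
By B\'ezout's inequality, the closure of its image has total degree $m^{O(1)}$.
This closure is a proper subset by generic smoothness, so a nonzero polynomial of degree at most $m^C$ vanishes on it.
Such a polynomial cannot vanish on the whole grid.
\end{proof}

\begin{theorem}\label{thm:cut}
Let $X\subseteq\PP^N_{\ZZ}$ be a regular projective arithmetic variety with $n:=\dim X_{\QQ}\geq2$.
For every $\eps>0$ there are $\eps$-small forms $s_2,\dots,s_n$ such that $Y:=X\cap\div(s_2)\cap\dots\cap\div(s_n)$ is a normal projective arithmetic surface.
\end{theorem}

\begin{proof}
Take $(\eps/3)$-small forms $t_0,\dots,t_n$ from Lemma~\ref{lem:noether}.
For $k\gg1$, replace them by $t_0^k$ and $t_i^k-c_it_0^k$, where $(c_i)$ is a regular value given by Lemma~\ref{lem:sard}.
The new forms $t_i$ are $(\eps/2)$-small of some degree $r$, they have no common zero on $X$, and
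\[
 Z:=X\cap\div(t_1)\cap\dots\cap\div(t_n)
\]
is finite over $\ZZ$ with \'etale generic fiber.
Let $F$ be the product of the primes over which $X$ or $Z$ is not smooth.
For $j\gg1$ and forms $f_i$ of degree $(j-2)r$, set
\begin{equation}\label{eqn:chain}
 s_i:=t_i^j+t_{i-1}t_0^{j-1}+t_1^2f_i\qquad(2\leq i\leq n).
\end{equation}

For any choice of the $f_i$, the set $Y\cap\div(t_1)$ equals $Z$.
Hence each fiber of $Y$ has pure dimension $1$, and each of its components meets $Z$.
Along $Z$ we have $ds_i=t_0^{j-1}dt_{i-1}$.
Thus, for $p\nmid F$, the scheme $Y$ is smooth over $\ZZ$ at the points of $Z_p$, and therefore at the generic points of $Y_p$.

Now let $p\mid F$.
We choose the $f_i$ modulo $p$.
Put $U:=(X_p)_{\red}\setminus\div(t_1)$ and $w_i:=s_i/t_1^j$.
Let $\mathcal{L}_c$ be the space of functions $Q/t_1^c$ on $U$ with $\deg Q=cr$.
By changing $f_i$ we can add any element of $\mathcal{L}_{j-2}$ to $w_i$.
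For $j\gg1$ we can thus prescribe the differentials of the $w_i$ at one smooth closed point of each component of $U$, and we make them independent there.
Let $\Sigma_1\subseteq U$ be the closed set where $U$ is singular or $dw_2\wedge\dots\wedge dw_n$ vanishes.
It has dimension at most $n-1$ and is defined by equations of degree $O(j)$.
It does not change when $p$-th powers are added to the $w_i$.

For $i=2,\dots,n$ in turn, we arrange that $\Sigma_i:=\Sigma_{i-1}\cap\{w_i=0\}$ has dimension at most $n-i$.
By B\'ezout's inequality, $\Sigma_{i-1}$ has $j^{O(1)}$ components.
Put $c:=\lfloor(j-2)/p\rfloor$.
On a component of positive dimension, some element of $\mathcal{L}_1$ is transcendental over $\FF_p$, so $\mathcal{L}_c$ restricts to a space of dimension greater than $c$.
Therefore $w_i+g^p$ vanishes identically on that component for a proportion at most $p^{-c}$ of the $g\in\mathcal{L}_c$.
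Since $j^{O(1)}p^{-c}<1$ for $j\gg1$, some $g$ works for all these components at once, and we replace $w_i$ by $w_i+g^p$.
In the end $\Sigma_n$ is finite, and $Y$ is regular along $Y_p$ outside the finite set $Z_p\cup\Sigma_n$.

Lift these choices to forms $f_i$ with coefficients in $[0,F)$.
By Lemma~\ref{lem:sard}, we can then subtract $c_it_1^j$ from $s_i$, with $c_i\in F\ZZ$ of size $j^{O(1)}$, so that $Y_{\QQ}$ is smooth off $Z$, hence everywhere.
This preserves both the shape \eqref{eqn:chain} and the classes modulo $F$.
We have $|s_i|\leq j^{O(1)}e^{\eps rj/2}$, so the $s_i$ are $\eps$-small for $j\gg1$.

The scheme $Y$ is cut out by $n-1$ equations in a regular scheme of dimension $n+1$ and has one-dimensional fibers.
It is therefore Cohen--Macaulay and flat over $\ZZ$.
We have shown that it is regular in codimension $1$, so it is normal.
Finally, $Y_{\QQ}$ is connected, being a complete intersection of positive dimension of ample divisors in the smooth connected scheme $X_{\QQ}$.
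Thus $Y$ is integral.
\end{proof}

The last lemma of this section will be used only for Theorem~C.

\begin{lemma}\label{lem:skolem}
Let $U\in\ZZ[T]$ be primitive, let $F\geq1$ be a squarefree integer, and let $\delta>0$.
There is an algebraic integer $\alpha$ such that $U(\alpha)$ is a unit, $h(\alpha)\leq\delta$, and $\QQ(\alpha)$ is unramified at the primes dividing $F$.
\end{lemma}

\begin{proof}
Let $V$ be $T_0$ times the homogenization of $U$, and put $a:=\deg V$.
By Lemma~\ref{lem:unit}, there is a $(\delta/2)$-small binary form $w$ with no zero on $\div(V)$.
Passing to a power, we make its degree $r$ as large as we like.

Let $p\mid F$, and let $v$ range over the binary forms of degree $r-a$ over $\FF_p$.
A multiple zero of $w+Vv$ is a closed point of $\Aff^1_{\FF_p}\setminus\div(V)$ of some degree $e\leq r/2$.
A given such point is a multiple zero for a proportion at most $p^{-2e}+p^{a-r-1}$ of the $v$.
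There are at most $p^e/e$ points of degree $e$, so the total proportion is at most $\sum_ep^{-e}/e+O(p^{-r/2})\leq\log2+o(1)<1$.

Hence there is an integral $v$, with coefficients in $[0,F)$, such that $w':=w+Vv$ is squarefree modulo each $p\mid F$.
For $r\gg1$ the form $w'$ is $\delta$-small.
It has no zero on $\div(V)$, so $\pm w'(1,T)$ is monic and $U$ takes unit values at its roots.
These roots generate fields unramified at each $p\mid F$.
The sum of their $r$ heights is the logarithmic Mahler measure of $w'$, which is at most $\log|w'|\leq\delta r$.
One of them therefore has height at most $\delta$.
\end{proof}

\section{Proofs}

The sieve behind Theorem~A uses two estimates for large primes.
Let $\mathcal{B}_d(H)$ be the set of integral binary forms of degree $d$ whose coefficients have absolute value less than $H$.

\begin{lemma}[{Bhargava--Shankar--Wang \cite[Theorem~5(a),(b)]{BSW}}]\label{lem:BSW}
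Let $d\geq3$ be odd, and let $\delta>0$.
The number of $G\in\mathcal{B}_d(H)$ whose discriminant is divisible by $p^2$ for some prime $p>Y$ is
\[
 O_{d,\delta}\bigl(H^{d+1+\delta}/Y+H^{d+1-1/(5d)+\delta}\bigr).
\]
\end{lemma}

In the next lemma, what matters is that the exponent of $\mu$ does not depend on $d$.

\begin{lemma}\label{lem:moving}
Let $b$ be a primitive irreducible binary form of degree $e\leq d$ and Mahler measure $\mu$.
Let $\iota\colon\Spec(O_L)\to\PP^1_{\ZZ}$ be the normalization of $\div(b)$, and let $\mathfrak{a}\subseteq O_L$ be a nonzero ideal.
If $H\geq\mu$, then
\[
 \#\{G\in\mathcal{B}_d(H)\mid0\neq\iota^*G\in\mathfrak{a}\cdot\iota^*\OO(d)\}=O_d\bigl(\mu^{e-1}H^{d+1}/N(\mathfrak{a})\bigr).
\]
\end{lemma}

\begin{proof}
Give $\OO(d)$ the metric $|G(z)|/\max(|z_0|,|z_1|)^d$.
Then $\iota^*\OO(d)$ has arithmetic degree $d\log\mu$.
Every nonzero $u\in\mathfrak{a}\cdot\iota^*\OO(d)$ therefore satisfies
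\[
 \prod_{\sigma\colon L\to\CC}|u|_\sigma\geq N(\mathfrak{a})/\mu^d=:\rho^e.
\]
So distinct elements of this lattice of rank $e$ are at distance at least $\rho$ for the norm $\max_\sigma|\cdot|_\sigma$.
The elements $\iota^*G$ have norm at most $(d+1)H$.
If a nonzero one lies in the lattice, then $\rho\leq(d+1)H$.
A comparison of volumes now bounds the number of possible nonzero values of $\iota^*G$ by $(3(d+1)H/\rho)^e=O_d(H^e\mu^d/N(\mathfrak{a}))$.

By Gauss's lemma, the forms with a given value of $\iota^*G$ make up a coset of the lattice with basis $bT_0^{d-e-i}T_1^i$, $0\leq i\leq d-e$.
These basis vectors have Euclidean length at most $2^e\mu\leq2^eH$.
After dehomogenizing, each Gram--Schmidt vector is $b(1,T)$ times a monic real polynomial, so its length is at least $\mu$ by Landau's inequality.
The covolume is thus at least $\mu^{d+1-e}$, and a coset has $O_d((H/\mu)^{d+1-e})$ elements in $\mathcal{B}_d(H)$.
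Multiplying the two bounds gives the lemma.
\end{proof}

\begin{theorem}\label{thm:surface}
Let $X\subseteq\PP^N_{\ZZ}$ be a normal projective arithmetic surface, and let $E$ be a finite set of closed points of $X$.
For every $\eps>0$ there is an $\eps$-small form whose divisor on $X$ is regular, irreducible, horizontal, and disjoint from $E$.
\end{theorem}

\begin{proof}
We add to $E$ the finitely many points at which $X$ is not regular.
Take $(\eps/2)$-small forms $t_0,t_1$ of degree $r$ from Lemma~\ref{lem:separable}.
The morphism $\phi:=(t_0:t_1)\colon X\to\PP^1_{\ZZ}$ is finite, and it is flat because $X$ is Cohen--Macaulay.
Let $B\subseteq\PP^1_{\ZZ}$ be the closure of the set consisting of $0$, $\infty$, and the branch points of $\phi_{\QQ}$.
Let $R\subseteq X$ be the reduced closure of $\phi^{-1}(B_{\QQ})$.
Put
\[
 k:=\deg R_{\QQ},\qquad h_0:=\max\{h(\beta)\mid\beta\in B(\overline{\QQ})\}.
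\]
Choose a finite set of primes $S_0$, containing the residue characteristics of $E$, such that
\begin{equation}\label{eqn:tail}
 (k+3)\sum_{p\notin S_0}p^{-2}\leq\frac14
\end{equation}
and such that the following hold over $\ZZ[1/S_0]$: the scheme $X$ is smooth, $R$ is \'etale and has the same points as $\phi^{-1}(B)$, and $\phi$ is \'etale off $R$.

Let $V:=\PP^1_{\ZZ[1/S_0]}\setminus B$, and let $\Gamma$ be the group of the Galois closure of the connected finite \'etale cover $\phi^{-1}(V)\to V$.
By the Chebotarev theorem for schemes \cite{Serre}, the closed points of $V$ with a given Frobenius class in $\Gamma$ have positive Dirichlet density.
The points whose residue field is not a prime field have density zero, as do those over finitely many primes.
We can therefore choose distinct primes $p_1,\dots,p_c\notin S_0$, all greater than $k$, and points $\xi_i\in V(\FF_{p_i})\subseteq\FF_{p_i}^\times$ whose Frobenius classes exhaust the conjugacy classes of $\Gamma$.
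Choose two further primes $p_0,\ell\notin S_0$ with $\ell>\deg\phi$, and set
\[
 S:=S_0\cup\{\ell,p_0,p_1,\dots,p_c\},\qquad F:=\prod_{p\in S}p^2.
\]
For $p\in S_0$, let $E_p\subseteq\PP^1_{\FF_p}$ be the finite set consisting of $0$, $\infty$, the points of $\phi(E)$ over $p$, and the points over which $(X_p)_{\red}\to\PP^1_{\FF_p}$ is not \'etale.

Now fix an odd integer $d\geq3$ that exceeds $k$, the degrees of all points of the sets $E_p$, and $9k^2h_0/\eps$.
From here on only $M$ varies: it tends to infinity through the powers of $\ell$.
Let $[M]$ be the endomorphism $T\mapsto T^M$ of $\PP^1_{\ZZ}$, and set
\[
 \psi:=[M]\circ\phi,\qquad H:=e^{\eps dM/3},\qquad s_G:=\psi^*G=G(t_0^M,t_1^M)
\]
for $G\in\mathcal{B}_d(H)$.
The form $s_G$ has degree $rdM$ and $|s_G|\leq(d+1)He^{\eps rdM/2}$, so it is $\eps$-small for $M\gg1$.
Over the primes outside $S_0\cup\{\ell\}$, the morphism $\psi$ is \'etale off $R$.

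\begin{claim}\label{claim:local}
For each $M$ there is a class $\mathcal{C}$ of binary forms of degree $d$ modulo $F$ with the following properties.
Every $G\in\mathcal{C}$ is irreducible over $\QQ$, the divisor $\div(s_G)$ is disjoint from $E$ and regular over $S$, and $\div(s_G)_{\QQ}$ is irreducible.
\end{claim}

\begin{proof}
For $p\in S_0$, we require $G$ to be irreducible modulo $p$.
Its zero has degree $d$ and so is not in $[M](E_p)$.
Since $p\neq\ell$, the morphism $\psi\colon(X_p)_{\red}\to\PP^1_{\FF_p}$ is \'etale over this zero.
Thus the zeros of $s_G$ on $(X_p)_{\red}$ are simple and lie outside $E$.

For the other $p\in S$, the scheme $X$ is smooth over $p$, so $p\notin\mm_x^2$ for every closed point $x\in X_p$.
We require $G\equiv T_1^d+p_0T_0^d\pmod{p_0^2}$.
At a zero $x$ of $s_G$ over $p_0$, we then have $s_G/t_0^{dM}\equiv p_0\not\equiv0\pmod{\mm_x^2}$.

Modulo $\ell$, we take $G$ irreducible.
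Since $[M]$ is bijective on the points of $\PP^1_{\FF_\ell}$, the section $s_G$ vanishes at no more than $\deg\phi<\ell$ points of $X_\ell$.
Modulo $p_i$ with $i\geq1$, we take $G$ to be the product of $T_1-\xi_i^MT_0$ and an irreducible form of degree $d-1$.
The multiple zeros of $s_G$ on $X_{p_i}$ then lie on $R$, so there are at most $k<p_i$ of them.

Thus, for $p\in\{\ell,p_1,\dots,p_c\}$, the section $s_G$ has fewer than $p$ multiple zeros $x$ on $X_p$, and $t_0$ does not vanish at them.
Replacing $G$ by $G+paT_0^d$ adds $pa$ to $s_G/t_0^{dM}$.
For each $x$, at most one $a\in\ZZ/p\ZZ$ gives an element of $\mm_x^2$.
Hence some class modulo $p^2$ makes $\div(s_G)$ regular over $p$.
These conditions together define $\mathcal{C}$.

For $G\in\mathcal{C}$, the polynomial $G(1,T^M)$ is Eisenstein at $p_0$, so it and $G$ are irreducible.
Let $\theta$ be a root.
For $i\geq1$, the element $\xi_i$ is a simple root of $G(1,T^M)$ modulo $p_i$.
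By Hensel's lemma, there is an embedding $\QQ(\theta)\to\QQ_{p_i}$ taking $\theta$ to a point of $V(\ZZ_{p_i})$ that reduces to $\xi_i$.
In particular $\theta\in V(\QQ(\theta))$, and the image of the associated homomorphism $\mathrm{Gal}(\overline{\QQ}/\QQ(\theta))\to\Gamma$ meets every conjugacy class.
A proper subgroup of a finite group cannot do so.
The homomorphism is therefore surjective, and $\div(s_G)_{\QQ}=\phi^{-1}(\theta)$ is irreducible.
\end{proof}

\begin{claim}\label{claim:sieve}
For $M\gg1$, at least half of the forms $G\in\mathcal{C}\cap\mathcal{B}_d(H)$ give a divisor $\div(s_G)$ that is regular over all $p\notin S$.
\end{claim}

\begin{proof}
The set $\mathcal{C}\cap\mathcal{B}_d(H)$ has $(1+o(1))(2H/F)^{d+1}$ elements.
Suppose that $\div(s_G)$ is not regular over some $p\notin S$.
Since $\psi$ is \'etale off $R$, one of the following holds in local trivializations:
\begin{enumerate}
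\item[(i)] $G\in\mm_\xi^2$ for some closed point $\xi\in\PP^1_{\ZZ}$ over $p$;
\item[(ii)] $s_G\in\mm_x^2$ for some $x\in R_p$.
\end{enumerate}
Both conditions depend only on $G$ modulo $p^2$.

A point $\xi$ of degree $e\leq d/2$ satisfies (i) for a proportion $p^{-3e}$ of the classes modulo $p^2$.
A point of larger degree satisfies it only if $p\mid G$.
The proportion of classes satisfying (i) is thus at most
\[
 \sum_{e\geq1}(p^e+1)p^{-3e}+p^{-d-1}\leq3p^{-2}.
\]
For a given $x$, condition (ii) defines the kernel of an additive map to $\OO_{X,x}/\mm_x^2$.
One of $T_0^d,T_1^d$ is sent to a unit, which has additive order $p^2$.
Since $R_p$ has at most $k$ points, the proportion for (ii) is at most $kp^{-2}$.

Uniformly for $p\leq H^{1/3}$, each class modulo $Fp^2$ has $(1+o(1))(2H/Fp^2)^{d+1}$ elements in $\mathcal{B}_d(H)$.
By \eqref{eqn:tail}, these primes remove a proportion at most $1/4+o(1)$ of $\mathcal{C}\cap\mathcal{B}_d(H)$.
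It remains to show that the primes $p>H^{1/3}$ remove $o(H^{d+1})$ forms.

If (i) holds, then either $p\mid G$, or $G$ defines over $\ZZ_{(p)}$ an order that is not maximal.
In both cases $p^2$ divides the discriminant of $G$, and Lemma~\ref{lem:BSW} with $Y=H^{1/3}$ gives the required bound.

For (ii), fix an irreducible component $R'$ of $R$.
Let $b$ be the primitive irreducible form defining $\psi(R')$, and use the notation of Lemma~\ref{lem:moving}.
Then $e\leq k$ and $\mu\leq\exp(kh_0M)$.
Our choice of $d$ gives
\begin{equation}\label{eqn:key}
 \mu^k\leq\exp(k^2h_0M)=o(H^{1/3}).
\end{equation}
The field $L$ is contained in the function field of $R'$, which is unramified at $p$.
So if (ii) holds at a point of $R'$, then $\iota^*G\in\mathfrak{p}^2\cdot\iota^*\OO(d)$ for one of the at most $k$ primes $\mathfrak{p}$ of $L$ over $p$.
Moreover $\iota^*G\neq0$, because $G$ is irreducible of degree $d>e$.
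By Lemma~\ref{lem:moving} and \eqref{eqn:key}, the number of forms concerned is
\[
 O_d\Bigl(k\mu^kH^{d+1}\sum_{p>H^{1/3}}p^{-2}\Bigr)=o(H^{d+1}).\qedhere
\]
\end{proof}

For $G$ as in Claim~\ref{claim:sieve}, the divisor $\div(s_G)$ is regular, is disjoint from $E$, and has exactly one horizontal component.
It could have a vertical component over $p$ only if $p\mid G$.
It would then contain all of $X_p$, which meets the horizontal component, contradicting regularity.
\end{proof}

We now return to Hermitian line bundles.
By $(*)$, there are $m_0\geq1$ and strictly small sections $e_0,\dots,e_N\in\Hz(X,m_0A)$ defining a closed immersion $X\subseteq\PP^N_{\ZZ}$.
Put $\lambda:=\max_i\|e_i\|_{\sup}<1$.
Every complex form $P$ of degree $r$ satisfies
\begin{equation}\label{eqn:norm}
 \|P(e_0,\dots,e_N)\|_{\sup}\leq|P|\lambda^r.
\end{equation}
Choose a closed point in the closure of each $x_i$, and let $E$ be the set of these points.
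A closed set that avoids $E$ avoids every $x_i$.

\begin{proof}[Proof of Theorem~A]
Take $0<\eps<-\log\lambda$.
By \eqref{eqn:norm}, $\eps$-small forms give strictly small sections.
If $n=1$, put $Y:=X$.
Otherwise take $s_2,\dots,s_n$ and $Y$ from Theorem~\ref{thm:cut}.
Let $s_1$ be given by Theorem~\ref{thm:surface} for $Y$ and $E\cap Y$.
The scheme $Y\cap\div(s_1)$ avoids $E$, and it is regular, integral, and finite flat over $\ZZ$.
It is therefore the spectrum of a ring of integers.
\end{proof}

\begin{remark}
The norm enters only through \eqref{eqn:norm}.
Theorem~A therefore also holds inside any graded linear series with a multiplicative norm in the sense of \cite{Ikoma}, provided that its strictly small sections of some degree define a closed immersion.
Moreover, for $n=1$, Claim~\ref{claim:sieve} yields $\gg e^{\eps d(d+1)M/3}$ sections of $mA$, where $m=m_0rdM$, and $d$ may be arbitrarily large.
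Hence, for every $C$, there are infinitely many $m$ for which more than $e^{Cm}$ strictly small sections of $m\overline{A}$ have a regular irreducible divisor.
\end{remark}

\begin{proof}[Proof of Corollary~B]
Let $Z$ be an effective cycle of dimension $a+1$, and let $s$ be a strictly small section of $m\overline{A}$ whose divisor meets $Z$ properly.
The induction formula for heights \cite[\S3.2]{BGS} reads
\[
 \widehat{\deg}\bigl(\widehat{c}_1(\overline{A})^{a}\mid Z\cdot\div(s)\bigr)
 =m\,\widehat{\deg}\bigl(\widehat{c}_1(\overline{A})^{a+1}\mid Z\bigr)+\int_{Z(\CC)}\log\|s\|\,c_1(\overline{A})^a,
\]
and the integral is nonpositive.
Applying this $n$ times, we see that $\overline{A}$ has arithmetic degree at most $m_1\cdots m_n\,\widehat{\deg}(\widehat{c}_1(\overline{A})^{n+1})$ on the curve of Theorem~A.
The generic point of that curve has degree $m_1\cdots m_n\deg(c_1(A_{\QQ})^n)$, so it satisfies the stated bound.
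By Theorem~A(2), there are infinitely many such points.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Let $F$ be a squarefree integer divisible by the prescribed primes, by the residue characteristics of $E$, and by the primes over which $X$ is not smooth.

We use the following case of \cite[Theorem~1.3]{Poonen}.
Let finitely many disjoint smooth equidimensional subschemes $U\subseteq\PP^N_{\FF_p}$ be given.
The proportion of forms of degree $r$ that meet each $U$ in a smooth scheme of dimension $\dim U-1$ (empty if $\dim U=0$) tends to $\prod_U\zeta_U(\dim U+1)^{-1}>0$ as $r\to\infty$.

For each $p\mid F$, partition $(X_p)_{\red}$ into smooth equidimensional strata, among them the points of $E\cap X_p$ and the complement of $E$ in the smooth locus of $X_p$.
Applying Poonen's theorem $n$ times in succession, we obtain forms $\sigma_1,\dots,\sigma_n$ such that, for every stratum $U$ and every $i$, the differentials of $\sigma_1,\dots,\sigma_i$ on $U$ are independent at all their common zeros.
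We may take the coefficients in $[0,F)$, and the degrees $r_i$ so large that
\begin{equation}\label{eqn:large}
 2e^2F\binom{r_i+N}{N}\lambda^{r_i}<1.
\end{equation}

Let $\Aff^D$ be the space of $n$-tuples of forms of degrees $r_1,\dots,r_n$.
For $1\leq i\leq n$, define $W_i\subseteq X_{\ZZ[1/F]}\times\PP^{i-1}\times\Aff^D$ by the following conditions on $(x,a,s)$:
\[
 s_1(x)=\dots=s_i(x)=0,\qquad a_1\,ds_1(x)+\dots+a_i\,ds_i(x)=0.
\]
Forms of positive degree generate the first-order jets, so $W_i$ is a vector bundle of rank $D-i-n$ over $X_{\ZZ[1/F]}\times\PP^{i-1}$.
It is thus flat over $\ZZ$ of relative dimension $D-1$.
Hence there is a primitive integral polynomial $u$ on $\Aff^D$ that vanishes on every $W_{i,\QQ}$, and by flatness on every $W_i$.

Take an integer $\kappa>\max(1,\deg u)$, put $k:=\kappa^{D-1}$, and set
\[
 s(T):=(\sigma_1,\dots,\sigma_n)+F\cdot(T,T^\kappa,\dots,T^{\kappa^{D-1}})\in\Aff^D(\ZZ[T]).
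\]
The substitution $y_j=T^{\kappa^{j-1}}$ is injective on monomials of degree less than $\kappa$.
So $u(s(T))$ is nonzero modulo every prime $p\nmid F$.
Apply Lemma~\ref{lem:skolem} to its primitive part with $\delta=1/k$.
We obtain an algebraic integer $\alpha$ such that $u(s(\alpha))$ is a unit away from $F$, $h(\alpha)\leq1/k$, and $K_1:=\QQ(\alpha)$ is unramified at the primes dividing $F$.

The numbers $\nu_\tau:=k\bigl(h(\alpha)-\log^+|\tau\alpha|\bigr)$, indexed by the embeddings $\tau\colon K_1\to\CC$, are invariant under complex conjugation and have sum zero.
For a large prime $\ell\nmid F$, Dirichlet's unit theorem gives $\eta_1\in O_{K_1}^\times$ with $\bigl|\log|\tau\eta_1|-\ell\nu_\tau\bigr|\leq\ell$ for all $\tau$.
Let $\eta$ be an $\ell$-th root of $\eta_1$, and set
\[
 K:=K_1(\eta),\qquad(s_1,\dots,s_n):=\eta\cdot s(\alpha).
\]
The extension $K/K_1$ is unramified outside $\ell$, so $K$ is unramified at the primes dividing $F$.
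At every complex place, $|\eta|\max(1,|\alpha|)^k\leq e^2$.
All coefficients of the $s_i$ are therefore bounded by $2e^2F$, and the $s_i$ are strictly small by \eqref{eqn:norm} and \eqref{eqn:large}.

Since $\eta$ is a unit, the $Y_i$ are also defined by $s(\alpha)$.
Over $O_K[1/F]$ they are smooth of the expected dimension, because $u(s(\alpha))$ is invertible there.
Over a prime $\mathfrak{p}\mid F$, the scheme $X_{O_K}$ is \'etale over $X$, hence regular, and $s(\alpha)\equiv(\sigma_1,\dots,\sigma_n)\pmod{\mathfrak{p}}$.
By the choice of the $\sigma_i$, each $Y_i$ is regular of codimension $i$ along this fiber, and its fiber has dimension at most $n-i$.
This proves (1).
The same choice shows that $Y_1$ has no point over $E$, which gives (3).
Transversality on the stratum formed by the remaining smooth points of $X_p$ gives (2).
\end{proof}

\end{document}
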